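\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\pf}{\noindent{\sl Proof:} }
\newcommand{\E}{\mathcal E}

\begin{document}

\title[Survival without percolation]{Survival without Percolation: The Planar Contact Process, Capacities and Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nearest neighbor contact process on $Z^2$ has a phase in which it survives while its upper invariant measure does not percolate. This answers, in two dimensions, a question of Liggett and Steif. We first show that a suitable capacity of the infected set is a submartingale. This gives $\lambda_c<0.56$ on $Z^2$, and it bounds $2d\lambda_c$ by the simple random walk Green function when $d\ge3$. We next show that at $\lambda=0.56$ the upper invariant measure is dominated by a high temperature Ising measure with a small external field. Finally, we show that this Ising measure does not percolate.
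\end{abstract}

\maketitle

\section{Introduction}

The contact process on $Z^d$ is the spin system in which an occupied site becomes vacant at rate 1, and a vacant site becomes occupied at rate $\lambda$ times the number of its occupied neighbors. Its upper invariant measure $\overline\nu_\lambda$ is nontrivial exactly when $\lambda>\lambda_c$. Liggett and Steif (2006) showed that $\overline\nu_\lambda$ dominates high density product measures for large $\lambda$. For $d\ge2$ there is therefore a second finite critical value,
$$\lambda_p=\inf\{\lambda:\text{ the occupied sites percolate under }\overline\nu_\lambda\}\ge\lambda_c .$$
Their Question 2 asks whether $\lambda_c<\lambda_p$. Our main result gives the answer in the plane.

\begin{thm}\label{main}
For the nearest neighbor contact process on $Z^2$,
$$\lambda_c<0.56\le\lambda_p .$$
\end{thm}

\noindent{\bf Remarks.} The density of $\overline\nu_\lambda$ tends to $0$ as $\lambda\downarrow\lambda_c$ (Bezuidenhout and Grimmett (1990)). This does not settle the question, because the correlation length diverges at the same time. Van den Berg (2011) proved that on $Z^2$ the cluster size has an exponential tail for $\lambda\in(\lambda_c,\lambda_p)$, and Theorem \ref{main} shows that this interval is not empty. R\'ath and Valesin (2022) proved the strict inequality when the infection has a sufficiently large range and percolation uses nearest neighbor edges. Fernley and Jacob (2026) proved it on regular trees. We do not answer the question for $d\ge3$.

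Survival will be proved by finding a submartingale, as in Holley and Liggett (1978). Ours is a capacity. The idea is simplest when simple random walk is transient, and it then yields the following bound. Let $G_d$ be the expected number of visits of simple random walk on $Z^d$ to its starting point.

\begin{thm}\label{green}
For $d\ge3$, $\lambda_c\le G_d/(2d)$. In particular, $\lambda_c<0.253$ on $Z^3$.
\end{thm}

The closest earlier results are the second moment bounds of Griffeath (1983) and Xue (2018). The latter is $(2G_d-1)/(2d)$, which gives $0.340$ on $Z^3$. Those arguments carry weights on the infected sites according to a fixed linear rule, whereas we optimize the weights for each configuration.

In the plane $G_2=\infty$. We make the walk transient by adding rare long jumps, which the contact process cannot imitate. An inequality for translates of a potential (Lemma \ref{shift}) bounds the effect of these jumps by nearest neighbor quantities, and we obtain the next result.

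\begin{thm}\label{surv}
On $Z^2$, $\lambda_c<0.56$.
\end{thm}

The best earlier bound known to us is $0.79$ (Stacey (1994)), and simulations give $\lambda_c\approx0.412$.

We turn to the absence of percolation. Write $n(x)$ for the number of occupied neighbors of $x$, and put
$$r=1.56 .$$
Let $\mu_z$ be the Ising measure on $\{0,1\}^{Z^2}$ under which the conditional odds that $x$ is occupied are $zr^{n(x)-2}$. Its interaction parameter is $\frac14\log r$ and its external field is $\frac12\log z$. It is unique by Dobrushin's criterion.

\begin{thm}\label{dom}
If $\lambda\le0.56$, then $\mu_{1.0842}$ stochastically dominates $\overline\nu_\lambda$.
\end{thm}

\begin{thm}\label{ising}
If $z<1.0845$, then $\mu_z$ does not percolate.
\end{thm}

Theorem \ref{main} is immediate from Theorems \ref{surv}, \ref{dom} and \ref{ising}.

\noindent{\bf Remarks.} (1) For $\lambda\le1/2$ we have $\lambda n\le r^{n-2}$ for $0\le n\le4$. A comparison of flip rates then shows that the zero field measure $\mu_1$ dominates $\overline\nu_\lambda$. Theorems \ref{dom} and \ref{ising} are needed to get from $1/2$ to $0.56$.

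(2) The proofs involve finitely many explicit numerical inequalities. We tabulate the intermediate values so that each inequality can be checked directly.

Section 2 introduces the capacities and contains the proof of Theorem \ref{green}. The planar walk is studied in Section 3, and Theorem \ref{surv} is proved in Section 4. Theorems \ref{dom} and \ref{ising} are proved in Sections 5 and 6. Section 7 lists some open questions.

\section{Capacities and Survival}

Let $-\Psi$ be the generator of a symmetric, irreducible, transient random walk on $Z^d$, and let $\Gamma=\Psi^{-1}$ be its Green function. Fix positive numbers $b,a_0,\dots,a_{2d}$. For a finite set $A$ of occupied sites, put $a(x)=a_{n(x)}$ and
$$F(A)=\max\Big\{2\sum_xw(x)-\sum_xa(x)w(x)^2-b\langle w,\Gamma w\rangle:\ w=0\text{ off }A\Big\}.$$
From now on $w$ is the maximizer, and $u=1-b\Gamma w$. Then
\begin{equation}\label{euler}
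u=aw\ \text{ on }A,\qquad \Psi u=-bw .
\end{equation}
Since $u\to1$ at infinity, the minimum principle gives $u>0$, and hence $w\ge0$.

Suppose $A'$ is obtained from $A$ by one birth or one death, and let $a'$ be the corresponding coefficients. If $w+v$ vanishes off $A'$, then using it as a test function gives
\begin{equation}\label{test}
F(A')-F(A)\ge2v(y)u(y)-\langle v,(a+b\Gamma)v\rangle-\sum_{A\cap A'}(a'-a)(w+v)^2 .
\end{equation}
The first term is present only for a birth, and $y$ is then the new site. Let $\Omega$ be the generator of the contact process $A_t$.

\begin{lemma}\label{sub}
If $\Omega F(A)\ge0$ for every finite $A$, then $\lambda\ge\lambda_c$.
\end{lemma}

\pf We have $0\le F(A)\le C|A|$, and $|A_t|$ is dominated by a Yule process. Thus $F(A_t)$ is a submartingale, and $E|A_t|\ge F(\{0\})/C>0$ if $A_0=\{0\}$. For $\lambda<\lambda_c$, however, $E|A_t|\to0$ (Bezuidenhout and Grimmett (1991); see also Aizenman and Jung (2007)). $\blacksquare$

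\medskip
\noindent{\sl Proof of Theorem \ref{green}:} Use the rate one simple random walk, take $b=a_j=1$, and write $G=G_d$. By (\ref{test}), a death at $x$ lowers $F$ by at most $(1+G)w(x)^2$. For a birth at a neighbor $y$ of $x\in A$, take $v$ to be the best multiple of $\delta_y-\frac{G-1}{G+1}\delta_x$. This shows that $F$ increases by at least $(1+G)u(y)^2/(4G)$.

By (\ref{euler}), the average of $u$ over the neighbors of $x\in A$ is $2w(x)$. The quantity $4w(x)u(y)-4w(x)^2$ is at most $u(y)^2$, and its sum over ordered pairs of neighbors $x,y\in A$ is nonpositive. Therefore
$$\frac1{2d}\sum_{x\in A,\ y\notin A,\ y\sim x}u(y)^2\ge4\sum_xw(x)^2 .$$
It follows that $\Omega F(A)\ge(1+G)(2d\lambda/G-1)\sum_xw(x)^2$. $\blacksquare$

\section{A Transient Walk in the Plane}

From now on $d=2$, and $e$ ranges over the four unit vectors. Put $m=1/400$, $y_i=\sin^2(k_i/2)$ and $s=y_1+y_2$. Thus $s$ is the Fourier symbol of simple random walk. Let $\Psi$ have symbol
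$$\psi(k)=\sum_{i=1}^2y_i^{3/4}(y_i+m)^{1/4}.$$
Let $\mathfrak a$ be the potential kernel of simple random walk. Its values at $(1,0)$, $(1,1)$, $(2,0)$, $(2,1)$ are $1$, $4/\pi$, $4-8/\pi$, $8/\pi-1$, and its values at $(2,2)$, $(3,0)$, $(3,1)$, $(4,0)$ exceed $1.69$ (Spitzer (1976), Section 15).

\begin{lemma}\label{walk}
(a) There are $q_n\ge0$ with $\sum nq_n\le0.0418$ such that
$$-\Psi f(x)=\frac14\sum_e\big[f(x+e)-f(x)\big]+\frac14\sum_e\sum_{n\ge1}q_n\big[f(x+ne)-f(x)\big].$$
(b) $\Gamma(0)\le3.6$.\\
(c) $\mathfrak a(x)-0.0045|x|^2\le\Gamma(0)-\Gamma(x)\le\mathfrak a(x)$.
\end{lemma}

\pf (a) With $\varrho(t)=((m-t)/t)^{1/4}/(\pi\sqrt2)$, we have
$$y^{3/4}(y+m)^{1/4}=y+\int_0^m\frac y{y+t}\,\varrho(t)\,dt .$$
For $y=\sin^2(k/2)$, $t/(y+t)$ is the characteristic function of a two sided geometric law. The integral therefore equals $\frac12\sum q_n(1-\cos nk)$ with $q_n\ge0$. Dividing by $y$ and averaging over $k$ gives
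$$\sum nq_n=\int_0^m\frac{\varrho(t)\,dt}{\sqrt{t(1+t)}}\le\frac{\sqrt m\,B(1/4,5/4)}{\pi\sqrt2}<0.0418 .$$

(b) Write $(\sqrt{y_1},\sqrt{y_2})=\sqrt s\,(\cos\phi,\sin\phi)$ and $h=(\cos^{3/2}\phi+\sin^{3/2}\phi)^4\in[1,2]$. Minkowski's inequality in $\ell^4$ gives
$$1/\psi\le s^{-3/4}(s+mh)^{-1/4}=E(s+mhX)^{-1}.$$
Here $X$ has the Beta$(1/4,3/4)$ law, so that $-E\log X=\pi/2+3\log2$.

Let $t>0$ and $\kappa=1/(1+t)$. The average of $(s+t)^{-1}$ over $k$ is $\frac2\pi\kappa K(\kappa)$, where $K$ is the complete elliptic integral. Since $\kappa K(\kappa)\le\log(4/\sqrt{1-\kappa^2})$, this average is at most $(\log(8/t)+2t)/\pi$. On $\{s\le1\}$, normalized Lebesgue measure in $k$ dominates $2\pi^{-2}ds\,d\phi$. Replacing $t$ by $th$ therefore lowers the average by at least $(I-t)/\pi$, where
$$I=\frac2\pi\int_0^{\pi/2}\log h\,d\phi=0.421\ldots$$
Taking $t=mX$, we get
$$\pi\Gamma(0)\le\log3200+\pi/2+3\log2+3m-0.42<3.6\pi .$$

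(c) We have $s\le\psi\le s+m/2$, so $0\le1/s-1/\psi\le m/(2s\psi)$. The average of $1-\cos(k\cdot x)$ over the lattice symmetries is at most $|x|^2s$. Now use (b). $\blacksquare$

\medskip
Write $p_e(x)=u(x+e)-u(x)$ and $J(x)=\frac14\sum_{e,n}q_n[u(x+ne)-u(x)]$. Then (\ref{euler}) says that
\begin{equation}\label{flux}
\frac14\sum_ep_e(x)+J(x)=bw(x).
\end{equation}
The term $J$ is flux that enters $A$ by long jumps, and births cannot use it. The next lemma bounds it with a constant that is linear in the length of the jump. The obvious quadratic bound would be useless, since transience requires $\sum n^2q_n=\infty$. The argument rests on Choquet's strong subadditivity, and it is a discrete analogue of the triangle inequality for the $d_1$ distance of Darvas (2015).

\begin{lemma}\label{shift}
$$\sum_xw(x)J(x)^+\le\frac{0.0836}4\sum_x\sum_e\Big[w(x)|p_e(x)|-\frac{p_e(x)^+\,p_{-e}(x)^+}{4b}\Big].$$
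\end{lemma}

\pf Let $\E(f,g)=\langle f,\Psi g\rangle$ on the Dirichlet space of the walk, and write $\E(f)=\E(f,f)$. Put $\operatorname{Cap}(g)=\min\{\E(f):f\ge g\}$. This functional is increasing, and $\E(f\vee f')+\E(f\wedge f')\le\E(f)+\E(f')$ implies
$$\operatorname{Cap}(g\vee g')+\operatorname{Cap}(g\wedge g')\le\operatorname{Cap}(g)+\operatorname{Cap}(g').$$
Let $U=\Gamma w$ and $U_\xi=U(\cdot+\xi)$. For every $f$,
\begin{equation}\label{pyth}
\E(f)-\E(U)=2\langle w,f-U\rangle+\E(f-U),
\end{equation}
so $\operatorname{Cap}(U)=\E(U)$ because $w\ge0$. Define $d(\xi)=\operatorname{Cap}(U\vee U_\xi)-\E(U)$. Taking $g=U\vee U_\xi$ and $g'=U_\xi\vee U_{\xi+\xi'}$ shows that $d(\xi+\xi')\le d(\xi)+d(\xi')$. Hence $d(ne)\le n\,d(e)$.

Let $f$ be the minimizer for $U\vee U_\xi$. By (\ref{pyth}) and its translate,
\begin{align*}
\langle w,(U-U_\xi)^+\rangle&\le\langle w,f-U_\xi\rangle=\langle w,f-U\rangle+\tfrac12\E(U-U_\xi)\\
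&\le\langle w,f-U\rangle+\E(f-U)+\E(f-U_\xi)\le2d(\xi).
\end{align*}
Therefore $\sum wJ^+\le2\big(\sum nq_n\big)\frac b4\sum_ed(e)$.

Finally, let $g=U_e-U=-p_e/b$. Using $U+g^+$ as a test function,
$$d(e)\le2\langle w,g^+\rangle+\E(g^+)=\langle w+w(\cdot+e),g^+\rangle+\E(g^+,g^-).$$
Also $\E(g^+,g^-)\le-\frac14\sum_xg^+(x-e)g^-(x)$. Thus
$$b\,d(e)\le\sum_x\Big[w\,p_e^-+w\,p_{-e}^+-\frac{p_e^+p_{-e}^+}{4b}\Big](x).$$
Now sum over $e$. $\blacksquare$

\medskip
We will also need to bound the energy of local test functions. Put
$$Q(R,T)=b\big[3.6(1-R-T)^2+2R+2.908\,T-1.26(R^2+T^2)-3.04\,RT\big].$$
This is a convex function.

\begin{lemma}\label{energy}
Let $\nu=\delta_0-\sum_em_e\delta_e-\sum_e\tau_e$, where $m_e\ge0$ and $\tau_e$ is a nonnegative measure of mass $T_e$ on the three neighbors of $e$ other than $0$. Let $R=\sum m_e$ and $T=\sum T_e$. If $T=0$, or if $m_e\le0.34$ for all $e$, then
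$$b\langle\nu,\Gamma\nu\rangle\le Q(R,T)+1.26\,b\sum_{x\ne0}\nu(x)^2+1.06\,b\sum_em_eT_e .$$
\end{lemma}

\pf Let $\alpha=\Gamma(0)-\Gamma$. Then
$$\langle\nu,\Gamma\nu\rangle=\Gamma(0)(1-R-T)^2-\sum_{x,y}\nu(x)\nu(y)\alpha(x-y).$$
Call the sites at $\ell^1$ distance 1 and 2 from $0$ the first and second shells. By Lemma \ref{walk}, $\alpha\ge1.26$ between distinct sites of the same shell. Between the two shells, $\alpha\ge0.99$ for neighbors and $\alpha\ge1.52$ otherwise.

A unit of $\tau_e$ at $2e$ therefore contributes at most $2(1.454-1.52R+0.53m_e)$ through its interaction with $0$ and the first shell. The same bound holds at a diagonal site $e+e'$, because $4/\pi+0.53m_{e'}\le1.454$. Collecting terms gives the result. $\blacksquare$

\section{Survival in Two Dimensions}

\noindent{\sl Proof of Theorem \ref{surv}:} Take $\lambda=0.56$, $b=0.26$, $\epsilon=0.098$, and
$$\begin{array}{c|ccccc}
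j&0&1&2&3&4\\\hline
a_j&0.99&1&1.04&1.085&1.13\\
c_j&0.67&0.79&0.92&1&1.03
\end{array}$$
Put $\rho_j=1/a_j$ and $\Delta_j=a_j-a_{j-1}$. We call $j=n(x)$ the type of $x\in A$, so that $w(x)=\rho_ju(x)$. Define
$$V(n,k,a)=\min_{R,T}\Big\{Q(R,T)+\frac{(a+1.26b)R^2+1.06\,bRT}n+\frac{(a_4+1.26b)T^2}k\Big\},$$
where $k=0$ means that $T=0$. All minimizers used below are nonnegative. Finally, let $(k_0,k_1,k_2,k_3)=(0,1/2,1,9/5)$. Suppose that in Lemma \ref{energy} each $\tau_e$ is uniform on $d_e$ sites. Only diagonal sites can be shared, each by two directions, so
\begin{equation}\label{overlap}
\sum_x\Big(\sum_e\tau_e(x)\Big)^2\le\sum_{e:\,d_e>0}T_e^2/k_{d_e}.
\end{equation}

\noindent{\sl Step 1: Deaths.} Put $D(j,d)=V(j,4k_d,a_3)$ for $j\ge1$, and $D(0,d)=3.6b$. The values, rounded up, are as follows.
$$\begin{array}{c|cccc}
D(j,d)&d=0&1&2&3\\\hline
j=0&.936&.936&.936&.936\\
1&.710&.612&.563&.522\\
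2&.589&.532&.502&.476\\
3&.513&.477&.458&.439\\
4&.461&.438&.424&.411
\end{array}$$
For $j\ge1$, each minimizer satisfies $1/8\le R/j\le0.34$.

Let $x\in A$ have type $j\ge1$. Let $d_e$ be the number of occupied neighbors of $x+e$ other than $x$, and let $(R^e,T^e)$ be the minimizer for $D(j,d_e)$. Build $\nu$ as in Lemma \ref{energy}, centered at $x$. Spread mass $\frac14\sum_eR^e$ evenly over the occupied neighbors of $x$, and for each $e$ spread mass $T^e/4$ evenly over the $d_e$ sites just counted. If $j=0$, take $\nu=\delta_x$.

Apply (\ref{test}) with $v=-w(x)\nu$. The function minimized in $V$ remains convex if its last term is dropped. So Lemma \ref{energy}, (\ref{overlap}) and Jensen's inequality give
\begin{equation}\label{death}
\begin{aligned}
F(A\setminus x)-F(A)\ge{}&-w(x)^2\Big[a_j+\frac14\sum_eD(j,d_e)\Big]\\
&+\sum_{x'\in A,\ x'\sim x}\Delta_{n(x')}\Big[w(x')^2+\frac14w(x)w(x')\Big].
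\end{aligned}
\end{equation}
Here we used that a neighbor $x'$ receives weight at least $w(x)/8$, and that its coefficient after the death is at most $a_3$.

\medskip
\noindent{\sl Step 2: Births.} For $0\le j\le3$, put $\sigma(j,1)=a_1+V(1,j,a_{j+1})$, and put $\sigma(j,n)=a_n+V(n,nk_j,a_{j+1})$ for $n\ge2$. The next table gives $\sigma$, rounded up, and the minimizing $R=R(j,n)$, rounded down.
$$\begin{array}{c|cccc}
\sigma;\ R&n=1&2&3&4\\\hline
j=0&1.700;\ .34&1.617;\ .53&1.587;\ .64&1.581;\ .71\\
1&1.647;\ .28&1.591;\ .45&1.565;\ .55&1.563;\ .62\\
2&1.612;\ .23&1.572;\ .40&1.551;\ .49&1.554;\ .55\\
3&1.586;\ .20&1.550;\ .35&1.536;\ .43&1.544;\ .49
\end{array}$$

Let $y\notin A$ have $n\ge1$ occupied neighbors, and build $\nu$ centered at $y$. An occupied neighbor $x$ of type $j$ receives mass $R/n$, and the $j$ occupied neighbors of $x$ share mass $T/n$ evenly, where $(R,T)$ is the minimizer for $\sigma(j,n)$. Apply (\ref{test}) with $v=\frac58u(y)\nu$, and use Lemma \ref{energy} and Jensen's inequality as before. We get
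\begin{equation}\label{birth}
n\big[F(A\cup y)-F(A)\big]\ge\sum_{x\in A,\ x\sim y}\big[Hu(y)^2+2h\,u(x)u(y)-n\Delta_{j+1}\rho_j^2u(x)^2\big],
\end{equation}
where $j=n(x)$, $H=\frac54-\frac{25}{64}\sigma(j,n)$ and $h=\frac58\Delta_{j+1}\rho_jR(j,n)$. From here on we use the tabulated values of $D$, $\sigma$ and $R$.

\medskip
\noindent{\sl Step 3: Adding the flux identity.} Multiply (\ref{flux}) by $8\lambda c_{n(x)}u(x)$ and sum over $x\in A$. Since $0.0836\max_jc_ja_j<\epsilon$, Lemma \ref{shift} gives
\begin{equation}\label{add}
0\ge\sum_{x\in A}\Big\{8\lambda bc_j\rho_ju^2-2\lambda\sum_e\Big[c_jup_e+\epsilon\rho_ju|p_e|-\frac{\epsilon\,p_e^+p_{-e}^+}{4b}\Big]\Big\},
\end{equation}
where $j=n(x)$ and all functions are evaluated at $x$.

Add the right side of (\ref{add}) to the lower bound for $\Omega F(A)$ given by (\ref{death}) and (\ref{birth}). The result has one term for each $x\in A$ and one term for each edge directed out of $x$. The term for $x$ is $s_ju(x)^2$, where $s_j=8\lambda bc_j\rho_j-\rho_j^2(a_j-j\Delta_j)$, so that
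$$(s_0,\dots,s_4)\ge(-.222,\ -.070,\ .142,\ .266,\ .317).$$

\noindent{\sl Step 4: Edges to vacant sites.} Let $y=x+e$ be vacant, with $n(y)=n$, and normalize so that $u(x)=1$. For any slope $g$, the summand in (\ref{birth}) minus $2gp_e(x)$ is at least
$$\Phi(g)=2g-(g-h)^2/H-n\Delta_{j+1}\rho_j^2 .$$
Dropping the term $p_e^+p_{-e}^+$, we see that the edge contributes at least
$$\lambda\min_\pm\Phi(c_j\pm\epsilon\rho_j)-\rho_j^2D(j,n-1)/4 .$$

We keep that term when $j\le1$ and both of $x\pm e$ are vacant. Call such an edge paired. For any $\ell>0$,
$$p_e^+p_{-e}^+\ge\ell\,(p_e^+\wedge\ell-\ell/2)+\ell\,(p_{-e}^+\wedge\ell-\ell/2).$$
So, with $\kappa=\epsilon\ell/(2b)$, the minimum above can be replaced for a paired edge by
$$\min\big\{\Phi(c_j+\epsilon\rho_j)+\kappa\ell,\ \Phi(c_j+\epsilon\rho_j-\kappa)-\kappa\ell,\ \Phi(c_j-\epsilon\rho_j)-\kappa\ell\big\}.$$
Take $\ell=0.26$ for $j=0$ and $\ell=0.38$ for $j=1$. The resulting lower bounds are as follows.
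$$\begin{array}{l|cccc}
&n=1&2&3&4\\\hline
j=0\text{, paired}&.061&.083&.087&.084\\
j=1\text{, paired}&.093&.123&.126&.117\\
j=1\text{, unpaired}&.078&.111&.116&.107\\
j=2&.059&.079&.078&.062\\
j=3&.044&.061&.056&.036
\end{array}$$

A site of type 0 thus contributes at least $4(.061)-.222>0$ in total. A site of type 1 has two paired edges and one unpaired edge. For $j\ge1$, the site term and the vacant edges together contribute at least $jt_ju(x)^2$, where
$$(t_1,t_2,t_3,t_4)=(.194,\ .130,\ .100,\ .079).$$
Share this amount equally among the $j$ remaining edges at $x$.

\medskip
\noindent{\sl Step 5: Edges inside $A$.} Let $x\sim x'$ in $A$ have types $j,j'$, and write $u=u(x)$, $u'=u(x')$. The two directed edges between them now carry at least
\begin{equation}\label{edge}
\beta_{jj'}u^2+\beta_{j'j}u'^2-2C_{jj'}uu'-2\lambda\epsilon(\rho_ju+\rho_{j'}u')|u-u'| .
\end{equation}
Here $C_{jj'}=\lambda(c_j+c_{j'})-(\Delta_j+\Delta_{j'})\rho_j\rho_{j'}/8$, and $\beta_{jj'}$ is the number $t_j+2\lambda c_j-\rho_j^2D(j,j'-1)/4$, rounded down:
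$$(\beta_{jj'})=\begin{pmatrix}
.901&.925&.938&.948\\
1.024&1.037&1.044&1.050\\
1.111&1.118&1.122&1.126\\
1.142&1.146&1.149&1.152
\end{pmatrix}.$$
We may assume $u\ge u'$. Then (\ref{edge}) is a quadratic form with positive diagonal and determinant
$$(\beta_{jj'}-2\lambda\epsilon\rho_j)(\beta_{j'j}+2\lambda\epsilon\rho_{j'})-\big[C_{jj'}-\lambda\epsilon(\rho_j-\rho_{j'})\big]^2 .$$
All sixteen determinants exceed $0.007$, the smallest being at $j=j'=4$. Hence $\Omega F\ge0$.

The inequalities for type 0 and for the determinants are strict, so they persist for some $\lambda<0.56$. Now apply Lemma \ref{sub}. $\blacksquare$

\section{Domination by an Ising Measure}

A direct comparison of flip rates would require $z\ge2\lambda=1.12$, because of the sites with two occupied neighbors. We do better by passing through an intermediate measure. Write $\eta^x$ for $\eta$ with $x$ made occupied, and write $\nabla_xf$ for the value of $f$ with $x$ occupied minus its value with $x$ vacant. If $\pi_x$ is the conditional probability that $x$ is occupied given the other sites, and $\phi$ does not depend on $\eta(x)$, then
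\begin{equation}\label{parts}
\operatorname{cov}\big(f,(\eta(x)-\pi_x)\phi\big)=E\big[\pi_x(1-\pi_x)\,\phi\,\nabla_xf\big].
\end{equation}

We first work on a large torus. Let $\mu^*$ be proportional to $e^{\Theta}\mu_{1.08}$, where
$$\Theta(\eta)=\sum_{x:\,n(x)\le1}\big(0.014-0.034\,\eta(x)\big).$$
Among the neighbors of $x$ that have exactly one occupied neighbor other than $x$, let $i$ be the number that are occupied and $l$ the number that are vacant. Under $\mu^*$, the conditional odds that $x$ is occupied are
$$O_x=1.08\,r^{n(x)-2}\exp\big(-0.034\cdot1_{\{n(x)\le1\}}+0.02\,i-0.014\,l\big).$$

\begin{prop}\label{super}
If $\lambda=0.56$, then $\int\Omega f\,d\mu^*\le0$ for all increasing $f$.
\end{prop}

\pf We have
$$\int\Omega f\,d\mu^*=\sum_x\sum_{\eta:\,\eta(x)=0}\mu^*(\eta)\,\big[\lambda n(x)-O_x\big]\,\nabla_xf(\eta).$$
For each $\eta$, and each ordered pair of vacant neighbors $x,y$ with $n(x)=1$ and $n(y)\ne1$, add
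$$0=0.02\,\mu^*(\eta^y)\big[\nabla_xf(\eta)+\nabla_yf(\eta^x)-\nabla_yf(\eta)-\nabla_xf(\eta^y)\big].$$
In this situation,
$$0.02\,\frac{\mu^*(\eta^y)}{\mu^*(\eta^x)}=0.02\,\frac{O_y(\eta^x)}{O_x(\eta^y)}\le0.0191\,O_y(\eta^x),$$
because $O_x(\eta^y)\ge1.08e^{-0.028}$. Also $0.02\,O_y(\eta)\le0.02(1.08)re^{0.06-0.014}<0.0353$.

After the addition, the coefficient of $\mu^*(\eta)\nabla_xf(\eta)$ is therefore at most
$$\begin{array}{ll}
0.56+0.0353(3-l)-O_x(1-0.0191\,i)&\text{if }n(x)=1,\\
1.12-0.02(2-i)-O_x(1+0.02\,l)&\text{if }n(x)=2,\\
0.56\,n(x)-O_x(1+0.02\,l-0.0191\,i)&\text{if }n(x)=0,3,4.
\end{array}$$
For $i,l\le4$ we have $e^{0.02i}(1-0.0191i)\ge1$ and $e^{-0.014l}(1+0.02l)\ge1$. The three lines are thus at most
$$0.6659-0.0353\,l-0.669e^{-0.014l},\qquad1.08+0.02\,i-1.08e^{0.02i},$$
and $0.56\,n(x)-1.08r^{n(x)-2}$, respectively. None of these is positive. $\blacksquare$

\begin{prop}\label{compare}
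The measure $\mu^*$ is dominated by $\mu_{z_1}$, where $z_1=1.08e^{0.0038}<1.0842$.
\end{prop}

\pf For $0\le t\le1$, tilt $\mu_{z_1}$ by $\exp[t(\Theta-0.0038|\eta|)]$, where $|\eta|$ is the number of occupied sites. At $t=1$ this gives $\mu^*$. It suffices to show that, under each tilted measure, $\operatorname{cov}(f,\Theta-0.0038|\eta|)\le0$ for increasing $f$. Write
$$\Theta-0.0038|\eta|=-0.034\sum_{n(x)\le1}(\eta(x)-\pi_x)+g,$$
where
$$g=0.034\sum_{n(x)\le1}\Big(\frac7{17}-\pi_x\Big)-0.0038|\eta| .$$
The first term has nonpositive covariance with $f$, by (\ref{parts}). The tilted measure need not be FKG, so we treat $g$ directly.

If $y\sim x$, then $0\le\nabla_x\pi_y\le\tanh[(\log r+0.068)/4]<0.1275$. Occupying $x$ changes the log odds at the end of each of the 12 two step paths from $x$ by at most $0.02$. Among the three paths through a given neighbor, either at most two decrease it by $0.02$ each, or at most three decrease it by $0.014$ each. Hence
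$$\sum_y|\nabla_x\pi_y|\le0.57,\qquad\sum_y(\nabla_x\pi_y)^-\le0.042 .$$
If $n(y)\le1$, the odds at $y$ are at most $z_1/r<0.7$, so $\pi_y\le7/17$. If $n(y)=1$, then also $\pi_y\ge0.39$. It follows that $-0.0233\le\nabla_xg\le-0.00237$.

Let $\phi$ solve the Poisson equation $\sum_y(\eta(y)-\pi_y)\nabla_y\phi=g-Eg$ for the heat bath dynamics. Applying $\nabla_x$ gives, for $\eta(x)=0$,
$$\nabla_x\phi+\sum_{y\ne x}(\eta(y)-\pi_y)\nabla_y\nabla_x\phi=\nabla_xg+\sum_{y\ne x}(\nabla_x\pi_y)\,\nabla_y\phi(\eta^x).$$
The sum on the left is nonnegative at a maximum of $\nabla_x\phi$ and nonpositive at a minimum. This gives first $\max|\nabla\phi|\le0.0233/0.43$. It then gives, for $M=\max\nabla\phi$,
$$M\le-0.00237+0.57M^++0.042(0.0233/0.43)<0.57M^+ .$$
Thus $M\le0$, and $\operatorname{cov}(f,g)\le0$ by (\ref{parts}). $\blacksquare$

\medskip
\noindent{\sl Proof of Theorem \ref{dom}:} We may take $\lambda=0.56$. Let $S(t)$ be the contact process semigroup. By attractiveness and the two propositions, $\mu^*S(t)\le\mu^*\le\mu_{z_1}$ on the torus. These inequalities pass to a subsequential weak limit on $Z^2$.

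The limit of $\mu^*$ is translation invariant. It gives no mass to the empty configuration, since its conditional odds are bounded below. Under $S(t)$ it therefore converges to $\overline\nu_\lambda$ (Liggett (1985), Chapter VI, Section 4). $\blacksquare$

\section{The Ising Model and Percolation}

We trade the external field against diagonal connections. This is the enhancement method of Menshikov (1987) and Aizenman and Grimmett (1991), which Menshikov and Pelikh (1989) used with explicit constants for independent site percolation.

Give the sites of a large box the Ising measure with odds $z_xr^{n(x)-2}$, where $1\le z_x\le1.085$. Declare each face of the lattice open with probability $t\le1/2$, independently. Two sites are {\sl joined} if they are neighbors, or if they are opposite corners of an open face. Let $\mathcal C$ be the event that a path of joined occupied sites crosses a given rectangle from left to right.

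Let $\pi_x(n)$ be the conditional probability that $x$ is occupied when $n(x)=n$. Note that
$$\pi_x(n+1)-\pi_x(n)\le\frac{\sqrt r-1}{\sqrt r+1}<\delta:=0.1108 .$$
Put $I_x=E[\pi_x;\ x\text{ is vacant and pivotal for }\mathcal C]$. Let $C(t)$ be the piecewise linear function with nodes
$$C(0)=3.76,\qquad C(1/3)=3.14,\qquad C(1/2)=3.62 .$$

\begin{prop}\label{pivot}
Summing over the sites of the rectangle at distance at least 3 from its boundary,
$$\sum_xI_x\le C(t)\,\frac{\partial}{\partial t}P(\mathcal C).$$
\end{prop}

\pf When $\mathcal C$ fails, let $L$ and $R$ be the sets of occupied sites connected to the left and right sides. Call other occupied sites {\sl idle}.

A {\sl target} is a face $f$, together with a configuration off $f$ in which $f$ is pivotal. In a target, $L$ and $R$ are defined with $f$ closed. Then $f$ has one corner in $L$, the opposite corner in $R$, and two vacant corners. The derivative $\partial P(\mathcal C)/\partial t$ is the total probability of all targets.

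Each configuration in which $x$ is vacant and pivotal has mass equal to $\pi_x$ times its probability. We distribute these masses among the targets. The {\sl load} on a target is the mass it receives divided by its probability. We must show that no load exceeds $C(t)$.

\medskip
\noindent{\sl Case 1: Two consecutive neighbors of $x$ lie in $L$ and $R$ respectively.} The face between them is closed and pivotal. Divide the mass equally among the faces of this kind at $x$. In this way a target receives from each vacant corner a load of at most
$$A=0.726(1-t).$$
It receives at most $A/2$ if that corner has two such faces.

\medskip
\noindent{\sl Case 2: One of $L,R$ contains no neighbor of $x$.} This set is joined to $x$ only diagonally. Let $m$ be the number of diagonal neighbors of $x$ in it. If both sets qualify, use the one with smaller $m$, and split the mass equally in a tie. Then $m\le2$, and if $m=2$ without a tie, then $n(x)\ge1$.

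Occupy $x$. Send equal shares to the $m$ faces concerned, with the other face closed if $m=2$. Summing over the original states of these faces, we find that a target receives from each occupied corner a load of at most
$$B=\max\Big\{\frac t{1+r^{-2}},\ \frac{t(2-t)}{2(1-t)(1+r^{-1})}\Big\}.$$

\noindent{\sl Case 3: Two opposite neighbors of $x$ lie in $L$ and $R$, and the other two are vacant or idle.} This is the only remaining possibility. Label the sites near $x$ as follows, with $N\in L$ and $S\in R$.
$$\begin{array}{cccc}
&N'&&\\
o&N&p&p'\\
W&x&E&E'\\
&S&q&q'
\end{array}$$
Let $f_1,f_2,f_3,f_4$ be the faces with diagonals $EN,ES,Ep',Eq'$.

Assign to the east side the share $\pi_x(2)/2+\delta1_{\{E\text{ occupied}\}}$, and likewise to the west side. The two shares add up to at least $\pi_x$. The east share is at most $h=0.2602$ if $E$ is vacant, and at most $h'=0.371$ otherwise. We describe where it goes. The same rules apply after any lattice symmetry or interchange of $L$ and $R$.

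Let $L^\circ,R^\circ$ be the sets $L,R$ after $p,E,q$ are vacated. They do not depend on $f_1,\dots,f_4$.

\medskip
Suppose first that $N\in L^\circ$ and $S\in R^\circ$. Fix everything except $p,E,q$ and $f_1,\dots,f_4$, and pool the east shares of the Case 3 configurations so obtained. Let $a,\omega,a'$ be the odds at $p,E,q$ when all three are vacant. Thus $\omega\ge r^{-2}$ and $r^{-1}\le a,a'\le1.085r$. Say that $L^\circ$ {\sl wraps} if it contains $E'$ or a site joined to $q$, and that $R^\circ$ wraps if it contains $E'$ or a site joined to $p$.

(a) Suppose neither set wraps. The pooled mass, relative to the state with $p,E,q$ vacant, is at most $h(1+a)(1+a')+h'\omega(1-t)^2$. The face $f_2$ is pivotal if $(p,E,q)=(1,1,0)$, or if $(p,E,q)=(0,1,0)$ and $f_1$ is open. If $q'\in R^\circ$, we must also require that $f_4$ be closed. The mirror statements hold for $f_1$. It is therefore enough to give each of these targets the load
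$$K_a=\max\frac{h(1+a)(1+a')+h'\omega(1-t)^2}{\omega[r(a+a')+2t]},$$
except that we give $K_a/(1-t)$ when the extra face is required to be closed. Call the latter load {\sl inflated}. Here and below, the maximum is over the allowed $a,a',\omega$.

Otherwise we may assume that $L^\circ$ wraps. Then $L^\circ$ closes a circuit through $N,x,E$, and through $q$ if $E'\notin L^\circ$. By planarity, $R^\circ$ does not wrap and $q'\notin R^\circ$.

(b) Suppose $E'\in L^\circ$. Then $\omega\ge r^{-1}$. In Case 3, $E$ is vacant, and $f_4$ is closed if $q$ is occupied. The face $f_2$ is pivotal in the states $(0,1,0)$ and $(1,1,0)$. Give these the load
$$K_b=\max\frac{h(1+a)(1+a'(1-t))}{\omega(1+ra)} .$$

(c) Suppose $E'\notin L^\circ$. Then $q$ is vacant in Case 3. Give $f_2$ the load
$$K_c=\max\frac{h(1+a)+h'\omega(1-t)^2}{\omega(ra+0.8t)}$$
in the state $(1,1,0)$, and call this load {\sl heavy}. Give $f_2$ the load $0.8K_c$ in the state $(0,1,0)$ with $f_1$ open.

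\medskip
It remains to treat the possibility that $N\notin L^\circ$ or $S\notin R^\circ$. Say $N\notin L^\circ$. Then every path from the left side to $N$ passes through $p$, and so $E$ is vacant.

(d) If none of $q,q',E'$ is in $R$, occupy $E$. This makes $f_2$ pivotal, with load at most $hr\le K_b$.

(e) Otherwise, vacate $N$ and occupy $x$. Call this an {\sl exchange}. The site $p$ remains in $L$. If $o$ is not in $L$ once $N$ is vacated, then $f_1$ is pivotal, and it receives the mass. If $o$ is still in $L$, divide the mass equally between $f_1$ and the face with diagonal $xo$, in each case with the other one closed. Since $2(1-t)\ge1$, the load is at most
$$\frac{z_Nr^2}{2(1+z_x)}<X:=0.661 .$$

\noindent{\sl Which loads can occur together.} Call a load from (a)--(d) a {\sl claim} by $x$ with middle site $E$. The target of such a claim has the following property.

\smallskip
$(*)$ One of $N,S$ is in $L$ and the other is in $R$, and this remains so if $E$ is vacated. Also $W\notin L\cup R$.
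\smallskip

\noindent The last assertion holds because a left--right path through $N,x,S$ separates the idle cluster of $W$, if there is one, from the sites that we changed. By $(*)$, each vacant corner makes at most one claim on a target. We need three further facts.

(i) {\sl An inflated claim is the only claim on its target.} Say the target is $f_2$. Then $S,q'\in R$, so $(*)$ fails for $q$ with either middle site. Moreover, $q$ has two faces of the kind in Case 1, so its Case 1 load is at most $A/2$.

(ii) {\sl If $x$ makes a heavy claim on $f_2$, then a claim by $q$ has load at most $K_b$.} A claim by $q$ with middle site $S$ would need the site below $q$ to be in $R$ and $q'\notin L$. Since $E'\notin L^\circ$, no site joined to $q$ could then be in $L^\circ$. So the middle site is $E$. Now $p$ plays the role of $E'$, and it lies in $L$ without the help of $x,E,E'$. The claim is therefore of kind (b) or (d).

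(iii) {\sl A target receives at most two exchanges. With one it receives at most one claim, and with two it receives none.} To see this, consider an exchange as in (e). Before the exchange, $S\in R$ and $E,W\notin R$. So the target and the newly occupied corner $x$ determine the vacated corner $N$. Also, the paths to $N$ cannot be forced through both $p$ and $o$, since both are neighbors of $N$. Thus there is at most one exchange for each occupied corner.

Next, $N$ makes no claim on the target. With middle site $x$, $(*)$ would give $N$ a neighbor in $R$ before the exchange. With middle site $p$, it would give a path to $N'$, and hence to $N$, that avoids $p$. With middle site $o$, it would require $p\notin L$.

Finally, suppose that two exchanges vacate the same corner $N$. The face cannot be the one with diagonal $xo$. Indeed, $p$ is in $L$ without the help of $o$, while $N\in R$ before the second exchange. So the face is $f_1$, and by symmetry the second exchange is the mirror image of the first, with $x$ and $p$ interchanged. The first exchange requires $S\in R$ and one of $q,q',E'$ in $R$. The second requires $p'\in L$ and one of $q,q',E'$ in $L$. This forces $q\in R$ and $E'\in L$. Now all neighbors of $E$ are in $L\cup R$, so $E$ makes no claim either. This proves (iii).

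\medskip
\noindent{\sl Adding up.} The maxima above are attained at endpoints of the ranges of $a,a',\omega$. We get the following upper bounds.
$$\begin{array}{c|ccccc}
t&A&B&K_a&K_b&K_c\\\hline
0&.726&0&1.039&.897&1.411\\
1/3&.484&.254&.800&.709&.951\\
1/2&.363&.458&.746&.615&.809
\end{array}$$
By (i)--(iii), the total load on a target is at most one of the following four expressions.
$$\begin{array}{l|ccc}
&t=0&1/3&1/2\\\hline
2A+2B+\max\{K_b+K_c,\,2K_a,\,2K_b,\,1.6K_c\}&3.76&3.14&3.14\\
2A+2B+X+\max\{K_a,K_b,K_c\}&3.53&3.09&3.12\\
\frac32A+2B+X+K_a/(1-t)&2.79&3.10&3.62\\
2A+2B+2X&2.78&2.80&2.97
\end{array}$$
Each expression is convex in $t$, and hence is at most $C(t)$. $\blacksquare$

\medskip
\noindent{\sl Proof of Theorem \ref{ising}:} Let $z_*=1.0845$. By Jensen's inequality,
$$(1-4\delta)\int_0^{1/2}\frac{dt}{C(t)}\ge0.5568\Big(\frac{1/3}{3.45}+\frac{1/6}{3.38}\Big)>0.0812>\log z_* .$$
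So there is a decreasing function $z(t)$ with $z(0)=z_*$, $z(1/2)=1$ and $|(\log z)'|\le(1-4\delta)/C(t)$.

Take the box $[-9n,9n]^2$ and the rectangle $[-3n,3n]\times[-n,n]$. Put $z_x=z(t)$ on $\Lambda=[-2n,2n]\times[-n/2,n/2]$. Put $z_x=z_*$ on the rest of the strip $|x_2|\le n/2$, and $z_x=1$ elsewhere.

Let $\theta$ be the bounded solution of $\theta_x-\delta\sum_{y\sim x}\theta_y=1_\Lambda(x)$. Then
$$0\le\theta_x\le(4\delta)^{\operatorname{dist}(x,\Lambda)}/(1-4\delta),$$
and the function $\sum_x\theta_x(\eta(x)-\pi_x)-\sum_{x\in\Lambda}\eta(x)$ is increasing. By the FKG inequality, (\ref{parts}) and Proposition \ref{pivot},
$$\frac{\partial P(\mathcal C)}{\partial\log z}=\operatorname{cov}\Big(1_{\mathcal C},\sum_{x\in\Lambda}\eta(x)\Big)\le\sum_x\theta_xI_x\le\frac{C(t)}{1-4\delta}\,\frac{\partial P(\mathcal C)}{\partial t}+o(1).$$
The error is uniform in $t$ as $n\to\infty$, since $\theta$ is exponentially small near the boundary of the rectangle. Hence, along the curve $z(t)$, the value of $P(\mathcal C)$ at $t=0$ exceeds its value at $t=1/2$ by at most $o(1)$.

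At $t=1/2$, the event $\mathcal C$ requires a crossing of $[-n,n]^2$. By Dobrushin's comparison theorem, the law of the sites in this square is within $o(1)$ of $\mu_1$ in total variation. Exactly one of the following occurs in the square: an occupied left--right crossing using open faces, or a vacant top--bottom crossing using closed faces. By symmetry, $P(\mathcal C)\le1/2+o(1)$.

At $t=0$, the law of the sites in $[-3n,3n]\times[-n/4,n/4]$ is within $o(1)$ of $\mu_{z_*}$. So the $\mu_{z_*}$-probability of a nearest neighbor left--right crossing of this rectangle is at most $1/2+o(1)$.

Higuchi (1993) proved that, above the critical temperature, the vacant $*$-clusters have exponential tails whenever the field is strictly above its percolation threshold; see also van den Berg (2008). If $\mu_z$ percolated for some $z<z_*$, the last crossing probability would therefore tend to 1. This is a contradiction. $\blacksquare$

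\section{Some Open Questions}

\noindent 1. Is $\lambda_c<\lambda_p$ on $Z^3$? Section 6 uses planarity throughout.

\smallskip
\noindent 2. Can the capacity method give $\lambda_c<1/2$ on $Z^2$? By Remark (1) after Theorem \ref{ising}, this would remove the need for the estimates of Sections 5 and 6.

\smallskip
\noindent 3. Fix $M$, and call two occupied sites of $Z^2$ adjacent if they are within distance $M$. Is there, for every $M$, some $\lambda>\lambda_c$ at which $\overline\nu_\lambda$ does not percolate in this sense?

\section*{References}
{\small\parindent=0pt\parskip=2pt

Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. {\sl J. Stat. Phys.} 63.

Aizenman, M. and Jung, P. (2007). On the critical behavior at the lower phase transition of the contact process. {\sl ALEA} 3.

van den Berg, J. (2008). Approximate zero-one laws and sharpness of the percolation transition in a class of models including two-dimensional Ising percolation. {\sl Ann. Probab.} 36.

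van den Berg, J. (2011). Sharpness of the percolation transition in the two-dimensional contact process. {\sl Ann. Appl. Probab.} 21.

Bezuidenhout, C. and Grimmett, G. (1990). The critical contact process dies out. {\sl Ann. Probab.} 18.

Bezuidenhout, C. and Grimmett, G. (1991). Exponential decay for subcritical contact and percolation processes. {\sl Ann. Probab.} 19.

Darvas, T. (2015). The Mabuchi geometry of finite energy classes. {\sl Adv. Math.} 285.

Fernley, J. and Jacob, E. (2026). Percolation of the contact process on the regular tree. arXiv:2609.09972.

Griffeath, D. (1983). The binary contact path process. {\sl Ann. Probab.} 11.

Higuchi, Y. (1993). A sharp transition for the two-dimensional Ising percolation. {\sl Probab. Theory Related Fields} 97.

Holley, R. and Liggett, T. M. (1978). The survival of contact processes. {\sl Ann. Probab.} 6.

Liggett, T. M. (1985). {\sl Interacting Particle Systems.} Springer.

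Liggett, T. M. and Steif, J. E. (2006). Stochastic domination: the contact process, Ising models and FKG measures. {\sl Ann. Inst. H. Poincar\'e Probab. Statist.} 42.

Menshikov, M. V. (1987). Quantitative estimates and rigorous inequalities for critical points of a graph and its subgraphs. {\sl Theory Probab. Appl.} 32.

Menshikov, M. V. and Pelikh, K. D. (1989). Percolation with several defect types. An estimate of critical probability for a square lattice. {\sl Math. Notes} 46.

R\'ath, B. and Valesin, D. (2022). On the threshold of spread-out contact process percolation. {\sl Ann. Inst. H. Poincar\'e Probab. Statist.} 58.

Spitzer, F. (1976). {\sl Principles of Random Walk,} 2nd ed. Springer.

Stacey, A. M. (1994). {\sl Bounds on the Critical Probability in Oriented Percolation Models.} Thesis, University of Cambridge.

Xue, X. (2018). An improved upper bound for critical value of the contact process on $Z^d$ with $d\ge3$. arXiv:1802.02394.

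}

\end{document}
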